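# The optimal Wegner estimate for arbitrarily deformed Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be an $n\times n$ symmetric random matrix whose independent entries have bounded densities. Farrell and Vershynin conjectured that $\|(A+W)^{-1}\|=O(\sqrt n)$ with high probability, uniformly over deterministic symmetric matrices $A$. We show that this is false without a tail assumption. We prove it, together with the optimal Wegner estimate, when the diagonal entries are in weak $L^1$ and the other entries are tight. The weak $L^1$ condition is sharp for the Wegner estimate. The main tool extends the Livshyts–Paouris–Pivovarov bound on slices of product densities from hyperplanes to quadrics.

## 1. Introduction

Let $H=A+W$, where $A$ is a deterministic real symmetric $n\times n$ matrix and $W$ is symmetric with independent entries $W_{ij}$, $i\le j$. Let $\mathcal N(H,I)$ be the number of eigenvalues of $H$ in an interval $I$. For $K\ge1$, consider the following conditions.

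- **(H1)** Every $W_{ij}$ has a density bounded by $K$.
- **(H2)** $\mathbb P(|W_{ij}|\le K)\ge 1/2$ for $i<j$.
- **(H3)** $\mathbb P(|W_{ii}|>t)\le K/t$ for all $i$ and all $t>0$.

### Previous results

Under (H1), Farrell and Vershynin [6] proved $\mathbb P(\|H^{-1}\|\ge tn^2)\le 8K/t$. They conjectured that the correct order is $\sqrt n$, as in the theorem of Sankar, Spielman and Teng [12] on non-symmetric Gaussian noise. Wegner's estimate [15],
$$\mathbb E\,\mathcal N(H,I)\le Kn|I|, \tag{1}$$
gives the order $n$.

For GOE and GUE noise, Aizenman, Peled, Schenker, Shamis and Sodin [1] proved the optimal bound $\mathbb E\,\mathcal N(H,I)\le C\sqrt n\,|I|$ for every $A$. Their proof uses rotation invariance. See also Bourgain [3] and, for the GUE, the work of Pchelin cited in [1].

For non-Gaussian noise, the known results of order $\sqrt n$ restrict $A$.

- Erdős, Schlein and Yau [5] and Maltsev and Schlein [8] treat scalar $A$ and sufficiently regular densities.
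- Vershynin [14] treats $\|A\|=O(\sqrt n)$, with tail $t^{-1/9}$ and an additive error.
- Campos, Jenssen, Michelen and Sahasrabudhe [4] treat $A=0$ and subgaussian entries, with tail $C/t+e^{-cn}$.

Tikhomirov [13] obtained the optimal shift-independent bound for non-symmetric matrices whose independent rows have rapidly decaying marginal densities. For symmetric matrices and arbitrary $A$, I know of no improvement on (1), even for entries uniform on $[-1,1]$.

### New results

**Theorem 1.** *Assume (H1)–(H3). There is $C=C(K)$ such that, for every $n$, every $A$, every interval $I$ and every $t>0$,*
$$\mathbb E\,\mathcal N(H,I)\le C\sqrt n\,|I|,\qquad \mathbb P\big(\|H^{-1}\|_{\rm HS}\ge t\sqrt n\big)\le \frac Ct .$$
*The same holds for Hermitian $A$ and $W$, if the off-diagonal entries of $W$ have independent real and imaginary parts satisfying (H1).*

This covers i.i.d. entries with any bounded density of finite mean, as well as Cauchy entries. The order $\sqrt n$ is optimal. Indeed, if $A=0$ and $|W_{ij}|\le1$, then $\operatorname{tr}H^2\le n^2$, so at least $3n/4$ eigenvalues lie in $[-2\sqrt n,2\sqrt n]$.

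The next theorem disproves the conjecture in its original generality and shows that the decay rate in (H3) cannot be relaxed.

**Theorem 2.** *(a) For every $n\ge2$ there are $A$ and $W$, satisfying (H1) and (H2) with $K=1$, such that $\mathbb P(\|H^{-1}\|\ge n/2)\ge 1/e$.*

*(b) Let $\omega\ge1$ be nondecreasing and unbounded. There is a random variable $\zeta$ with density at most $1$ and $\mathbb P(|\zeta|>t)\le4\omega(t)/t$ for all $t>0$, such that if the $W_{ij}$ are i.i.d. copies of $\zeta$, then for every $n$*
$$\sup_{A,I}\ \mathbb E\,\mathcal N(H,I)/|I|\ge n/8 .$$

**Corollary 3.** *Let $H=A+\bigoplus_\alpha W_\alpha$, with independent blocks of sizes $n_\alpha$ satisfying (H1)–(H3). Then $\mathbb E\,\mathcal N(H,I)\le C|I|\sum_\alpha\sqrt{n_\alpha}$. In particular, if $W$ satisfies (H1)–(H3) and $1\le b\le n$ is an integer, the band matrix $H_{ij}=b^{-1/2}W_{ij}\mathbf 1_{|i-j|<b}$ satisfies $\mathbb E\,\mathcal N(H,I)\le Cn|I|$.*

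The Gaussian case of Corollary 3 is due to Peled, Schenker, Shamis and Sodin [9]. The fixed-vector and Minami estimates of [1] are not addressed here.

### The method

Livshyts, Paouris and Pivovarov [7] sharpened a result of Rudelson and Vershynin [10] as follows.

> **(LPP)** If $Y$ has independent coordinates with densities at most $K$, then its orthogonal projection onto any $d$-dimensional subspace has density at most $(\sqrt2K)^d$.

Their idea is to carry out Ball's cube slicing argument [2] uniformly over all bounded product densities. It combines Fourier inversion with an induction on the dimension, according to whether a unit normal has a coordinate exceeding $1/\sqrt2$.

As a function of one row of $H$, the condition $\det H=0$ defines a quadric. We therefore use these ingredients, and (LPP) itself, to slice by quadrics.

For a matrix $M$ with singular values $s_1\ge s_2\ge\cdots$, put
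$$\|M\|_{>k}=\Big(\sum_{l>k}s_l^2\Big)^{1/2}=\min_{\operatorname{rank}L\le k}\|M-L\|_{\rm HS}.$$
This quantity does not increase on passing to a submatrix or multiplying by a contraction. Let $\mathcal P_K$ be the class of random vectors, of any dimension, with independent coordinates, each supported in an interval of length $2$ and with density at most $K$.

**Theorem 4.** *There are $k=k(K)\ge2$ and $C=C(K)$ with the following property. Let $\xi\in\mathcal P_K$ and $q(x)=\langle Qx,x\rangle+\langle v,x\rangle+q_0$, with $Q$ symmetric. For every integrable $\varphi\ge0$, every polynomial $P\ge0$ of degree at most $4$, and every $\rho>0$,*
$$\mathbb E\Big[\varphi(q(\xi))\,P(\xi)\,\mathbf 1\{|\nabla q(\xi)|+\|Q\|_{>k}\ge\rho\}\Big]\le\frac C\rho\,\|\varphi\|_{L^1(\mathbb R)}\,\|P(\xi)\|_2 .$$

Here $\|\cdot\|_p$ denotes the $L^p$ norm of a random variable. We apply Theorem 4 to each row of $H$, and replace rotation invariance by a sum rule linking the rows. The idea of comparing different rows for this purpose appears, in another form, in [13].

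Throughout, $C,c>0$ depend only on $K$. We use two standard facts.

- **Chernoff's bound.** A sum of independent $[0,\beta]$-valued variables with mean at least $\mu$ is below $\mu/2$ with probability at most $e^{-\mu/(8\beta)}$.
- **Moment bounds.** If $\xi\in\mathcal P_K$ is centred, the Hoeffding and Hanson–Wright inequalities [11] give
$$\|\langle v,\xi\rangle\|_6\le C|v|,\qquad \|\langle M\xi,\xi\rangle-\mathbb E\langle M\xi,\xi\rangle\|_6\le C\|M\|_{\rm HS}. \tag{2}$$

## 2. Three lemmas

The first lemma is a form of the anisotropic small-ball estimate of [10].

**Lemma 5.** *If $Y$ has independent coordinates with densities at most $K$, then $\mathbb E\,e^{-|MY+z|^2}\le C\|M\|_{>2}^{-3}$ for every matrix $M$ and vector $z$.*

*Proof.* Projecting $z$ onto the range of $M$ and translating $Y$, we may assume $z=0$. Let $\tau=\|M\|_{>2}>0$.

The numbers $\min(1,3s_l^2/\tau^2)$ have sum at least $3$: either the first three equal $1$, or those with $l\ge3$ sum to $3$. A vector with entries in $[0,1]$ and sum $3$ is a convex combination of $0$–$1$ vectors with three ones. Hence
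$$M^TM\succeq\frac{\tau^2}3\sum_\alpha c_\alpha\Pi_\alpha$$
for some convex combination of rank-three orthogonal projections $\Pi_\alpha$. By convexity and (LPP),
$$\mathbb E\,e^{-|MY|^2}\le\sum_\alpha c_\alpha\,\mathbb E\,e^{-\tau^2|\Pi_\alpha Y|^2/3}\le(\sqrt2K)^3(3\pi/\tau^2)^{3/2}.\qquad\square$$

Write $M_G$ for the submatrix with rows in $G$, and $M_{GG'}$ for the one with rows in $G$ and columns in $G'$.

**Lemma 6.** *Suppose the rows of $M$ have length at most $\lambda$. Let $G$ contain each row index independently with probability $p$. For positive integers $j,m$ with $m\ge4j/p$,*
$$\mathbb P\Big(\|M_G\|_{>j}^2<\tfrac p4\|M\|_{>m}^2\Big)\le\exp\Big(-\tfrac p8\max\big\{m,\ \|M\|_{>m}^2/\lambda^2\big\}\Big).$$

*Proof.* Let $\tau=\|M\|_{>m}>0$. Form $M'$ by replacing each singular value $s_l$ by $\min(s_l,\tau/\sqrt m)$. This multiplies $M$ on the right by a contraction.

Either the first $m$ new singular values equal $\tau/\sqrt m$, or those with $l>m$ are unchanged. Thus $\|M'\|_{\rm HS}\ge\tau$. The rows of $M'$ have squared length at most $\min(\lambda^2,\tau^2/m)$.

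By Chernoff's bound, $\|M'_G\|_{\rm HS}^2\ge p\tau^2/2$ outside an event of the stated probability. In that case
$$\|M_G\|_{>j}^2\ge\|M'_G\|_{>j}^2\ge p\tau^2/2-j\tau^2/m\ge p\tau^2/4.\qquad\square$$

The third lemma shows that an estimate which is uniform over bounded product densities automatically admits polynomial weights. The proof uses a version of the noise operator.

**Lemma 7.** *Let $\Psi\ge0$ satisfy $\mathbb E\Psi(\xi)\le D$ for all $N$-dimensional $\xi\in\mathcal P_{2K}$. Then $\mathbb E[\Psi(\xi)P(\xi)]\le CD\|P(\xi)\|_2$ for all $N$-dimensional $\xi\in\mathcal P_K$ and all polynomials $P$ of degree at most $4$.*

*Proof.* Translate so that the density $f_j$ of $\xi_j$ is supported in $[-1,1]$. Let $\phi_{j0}=1,\phi_{j1},\dots,\phi_{j4}$ be its first orthonormal polynomials. By Chebyshev's inequality, $|\phi_{jl}|\le\sqrt2$ on a subset of $[-1,1]$ of length at least $1/(2K)$. The Remez inequality then gives $|\phi_{jl}|\le C$ on $[-1,1]$.

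So for some $\varepsilon=\varepsilon(K)\in(0,1)$,
$$\kappa_j(x,z)=1+\varepsilon\sum_{l=1}^4\phi_{jl}(x)\phi_{jl}(z)\in[0,2]\qquad(|x|,|z|\le1).$$
For each $z$, the function $\kappa_j(\cdot,z)f_j$ is a probability density bounded by $2K$.

Expand $P=\sum_\alpha c_\alpha\phi_\alpha$ in the product orthonormal basis, and put $\tilde P=\sum_\alpha\varepsilon^{-|\operatorname{supp}\alpha|}c_\alpha\phi_\alpha$. If $\xi'$ is an independent copy of $\xi$, then $P(x)=\mathbb E[\tilde P(\xi')\prod_j\kappa_j(x_j,\xi_j')]$. Integrating first in $\xi$ gives
$$\mathbb E[\Psi(\xi)P(\xi)]\le D\,\mathbb E|\tilde P(\xi')|\le D\varepsilon^{-4}\|P(\xi)\|_2.\qquad\square$$

## 3. Slicing by quadrics: proof of Theorem 4

We prove that, for a suitable $k$, all $\xi\in\mathcal P_K$ and all bounded intervals $I$,
$$\mathbb P(q(\xi)\in I)\le C|I|/\|Q\|_{>k}, \tag{3}$$
$$\mathbb P\big(q(\xi)\in I,\ |\nabla q(\xi)|\ge\rho\big)\le C|I|/\rho. \tag{4}$$
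These give Theorem 4 for $P=1$ and $\varphi=\mathbf 1_I$, hence for $P=1$ and every $\varphi$. Applying this with $2K$ in place of $K$, and then Lemma 7, gives the general case.

We may assume that the density $f_j$ of $\xi_j$ is supported in $[-1,1]$.

### Proof of (3)

**Step 1: one coordinate.** Put
$$a_j(y,s)=\int f_j(x+\tfrac y2)f_j(x-\tfrac y2)e^{isx}\,dx,\qquad g_j(y)=a_j(y,0).$$
Then $g_j\le K$ is a probability density on $[-2,2]$, so $\int g_j^3\ge1/16$.

Fix $y$ and $s\ne0$, and drop the index $j$. For a suitable phase $\alpha$,
$$g-|a|=\int\big(1-\cos(sx-\alpha)\big)f(x+\tfrac y2)f(x-\tfrac y2)\,dx .$$
Let $\delta=g\min(1,|s|)/(12K^2)\le1$. The set of $x\in[-1,1]$ with $\operatorname{dist}(sx-\alpha,2\pi\mathbb Z)\le\delta$ has length at most $6\delta/\min(1,|s|)$. It therefore carries at most half of the total mass $g$. Hence
$$g-|a|\ge c_0\,g^3\min(1,s^2)\ge c_0\,g^3(1-e^{-s^2/4}),$$
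where $c_0=c_0(K)\in(0,1)$.

Set $p=c_0/16$, $g_j^+=g_j^3/\int g_j^3$ and $g_j^-=(g_j-pg_j^+)/(1-p)$. Since $pg_j^+\le c_0g_j^3\le g_j$, both $g_j^\pm$ are probability densities bounded by $16K^3$, and
$$|a_j(y,s)|\le(1-p)\,g_j^-(y)+p\,g_j^+(y)\,e^{-s^2/4}. \tag{5}$$

**Step 2: three distinguished rows.** Let $m=\lceil8/p\rceil$ and $k=m+2$. We may assume $\tau:=\|Q\|_{>k}>0$.

Choose a set $J$ of three rows of $Q$ spanning a parallelepiped of maximal volume. Let $\lambda>0$ be the smallest distance from one of these rows to the span of the other two, and let $V$ be that span. By maximality, every row of $Q$ is within $\lambda$ of $V$.

The inverse squares of the three distances sum to $\sum_{l\le3}s_l(Q_J)^{-2}$. Hence $\|Q_J\|_{>2}\ge\lambda/\sqrt3$.

The matrix $M=Q\Pi_{V^\perp}$ has rows of length at most $\lambda$, and $\|M\|_{>m}\ge\tau$. If $G$ contains each index independently with probability $p$, Lemma 6 with $j=2$ gives
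$$\mathbb E\,\|Q_{G\cup J}\|_{>2}^{-3}\le C\tau^{-3}+C\lambda^{-3}e^{-p\tau^2/(8\lambda^2)}\le C\tau^{-3}. \tag{6}$$

**Step 3: Fourier inversion.** Each $f_j$ is at most $C$ times the standard Gaussian density. At the cost of a constant factor, we may therefore replace the three variables $\xi_j$, $j\in J$, by standard Gaussians. For these, $a_j(y,s)=g_j(y)e^{-s^2/4}$, where $g_j$ is the $N(0,2)$ density.

Since $q(x+\frac y2)-q(x-\frac y2)=2\langle Qy,x\rangle+\langle v,y\rangle$, Weyl differencing gives
$$|\mathbb E\,e^{itq(\xi)}|^2\le\int\prod_j\big|a_j\big(y_j,2t(Qy)_j\big)\big|\,dy .$$
Insert (5) for $j\notin J$ and expand the product. The result is $\mathbb E\exp(-t^2|Q_{G\cup J}Y|^2)$, where, conditionally on $G$, the vector $Y$ has independent coordinates with densities at most $16K^3$.

By Lemma 5 and (6), this is at most $C|t\tau|^{-3}$. Thus
$$\int|\mathbb E\,e^{itq(\xi)}|\,dt\le\int\min(1,C|t\tau|^{-3/2})\,dt\le C/\tau,$$
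and Fourier inversion proves (3). $\square$

### Proof of (4)

On a line parallel to $e_j$, the set $\{|\partial_jq|\ge\rho\}$ consists of at most two intervals, on each of which $q$ is monotone. Hence
$$\mathbb P(q\in I,\ |\partial_jq|\ge\rho)\le2K|I|/\rho. \tag{7}$$
Let $\Lambda$ be the best constant in (4) over all $q,I,\rho$ and all $\xi\in\mathcal P_K$ of dimension at most $N$. By (7), $\Lambda\le2KN^{3/2}<\infty$. We shall show that $\Lambda\le C+\Lambda/2$.

Let $F_j$ be the distribution function of $\xi_j$, and let $\psi_j=F_j(1-F_j)\le\frac14\mathbf 1_{[-1,1]}$. Write
$$\mathbb E_j[g]=\mathbb E\int g(\xi_1,\dots,\xi_{j-1},x,\xi_{j+1},\dots)\,\psi_j(x)\,dx .$$

**Step 1: splitting the gradient.** Take $k$ for which (3) holds in $\mathcal P_{2K}$, and put $\tau=\|Q\|_{>k}$. If $\rho\le\tau$, then (3) suffices. Assume $\rho>\tau$.

Write $Q=Q_0+Q_1$ with both matrices symmetric, $\operatorname{rank}Q_0\le k$ and $\|Q_1\|_{\rm HS}=\tau$. Then
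$$\nabla q(x)=y(x)+z(x),\qquad z(x)=2Q_1(x-\mathbb E\xi),$$
where the affine map $y$ takes values in a subspace $V$ of dimension $d$, with $1\le d\le k+1$.

By (2), $\|z_j(\xi)^2\|_2\le C|Q_1e_j|^2$. This remains true if $\xi_j$ is replaced by a uniform variable on $[-1,1]$. So (3) and Lemma 7 give
$$\mathbb E[\mathbf 1_I(q)|z|^2]+\sum_j\mathbb E_j[\mathbf 1_I(q)z_j^2]\le C\tau|I| . \tag{8}$$
(If $\tau=0$, then $z=0$.) In particular,
$$\mathbb P(q\in I,\ |z|>\rho/10)\le C|I|/\rho. \tag{9}$$

If $|\nabla q|\ge\rho$ and $|z|\le\rho/10$, then $|y|\ge0.9\rho$. Cover $\{y\in V:|y|\ge0.9\rho\}$ by closed cubes $\mathcal C_\theta\subset V$, with centres $\theta$ and circumradii $|\theta|/(10\sqrt d)$, such that
$$|\theta|\ge0.9\rho,\qquad\sum_\theta|\theta|^{-1}\le C/\rho. \tag{10}$$
To do this, take a finite cover of the shell $0.9\rho\le|y|\le1.8\rho$ and dilate it by powers of $2$.

Fix $\theta$. The set $\Omega=\{x:y(x)\in\mathcal C_\theta\}$ is an intersection of $2d$ possibly degenerate half-spaces $\Omega_l$.

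**Step 2: integration by parts.** We claim that the numbers $D_j=\mathbb E_j[\mathbf 1_\Omega\mathbf 1_I(q)\,\partial_jq]$ satisfy
$$\Big(\sum_jD_j^2\Big)^{1/2}\le(2d+1)|I| . \tag{11}$$
The argument follows the classical bound on influences of monotone Boolean functions.

Put $\Phi(t)=|I\cap(-\infty,t]|$. On a line parallel to $e_j$, let $[\alpha,\beta]$ be the set of $x_j\in[-1,1]$ for which $x\in\Omega$, if this set is nonempty. Then
$$\int_\alpha^\beta\mathbf 1_I(q)\,\partial_jq\;\psi_j\,dx_j=\int_\alpha^\beta\Phi(q)(2F_j-1)f_j\,dx_j+\big[\Phi(q)\psi_j\big]_\alpha^\beta .$$
We have $\psi_j(\pm1)=0$. Any other endpoint is a point $t_l$ at which the line crosses the boundary of some $\Omega_l$. For such a crossing,
$$\int\mathbf 1_{\Omega_l}(2F_j-1)f_j\,dx_j=\pm\psi_j(t_l),$$
and the sign depends only on $j$ and $l$, not on the line.

Averaging over lines, with $\chi_j=2F_j(\xi_j)-1$, we obtain
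$$|D_j|\le\big|\mathbb E[\Phi(q)\mathbf 1_\Omega\chi_j]\big|+|I|\sum_{l=1}^{2d}\big|\mathbb E[\mathbf 1_{\Omega_l}\chi_j]\big| .$$
The $\chi_j$ are orthogonal and have $L^2$ norm at most $1$. Bessel's inequality now gives (11).

**Step 3: choosing a coordinate.** On $\Omega$ we have
$$|y_j-\theta_j|\le\gamma_j:=\frac{|\theta|\,|\Pi_Ve_j|}{10\sqrt d},\qquad\text{and}\qquad\sum_j\gamma_j^2=\frac{|\theta|^2}{100}.$$
Let $J=\{j:|\theta_j|\ge2\gamma_j\}$. Then $\sum_{j\in J}\theta_j^2\ge0.96|\theta|^2$. For $j\in J$, on $\Omega$,
$$\theta_j\,\partial_jq\ge\theta_j^2/2-|\theta_jz_j|\ge\theta_j^2/4-z_j^2 .$$
By (8) and (11),
$$\tfrac14\sum_{j\in J}\theta_j^2\,\mathbb E_j[\mathbf 1_\Omega\mathbf 1_I(q)]\le\sum_{j\in J}\theta_jD_j+C\tau|I|\le C|\theta||I| .$$
We can therefore fix $j$ such that
$$\mathbb E_j[\mathbf 1_\Omega\mathbf 1_I(q)]\le C|I|/|\theta| . \tag{12}$$

**Step 4: the dichotomy.** Let $\mathcal E_\theta=\{q\in I,\ \xi\in\Omega,\ |z|\le\rho/10\}$. On this event $|\nabla q-\theta|\le|\theta|/4$.

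If $|\theta_j|\ge|\theta|/\sqrt2$, then $|\partial_jq|\ge|\theta|/3$ on $\mathcal E_\theta$. In this case (7) gives $\mathbb P(\mathcal E_\theta)\le6K|I|/|\theta|$.

Otherwise, the gradient of $q$ in the variables other than $x_j$ has length at least $|\theta|/3$ on $\mathcal E_\theta$. Fix $\varepsilon\in(0,1/2)$ and split $\mathcal E_\theta$ into two parts.

- Where $F_j\in[\varepsilon,1-\varepsilon]$, we have $f_j\le2K\psi_j/\varepsilon$. By (12), this part has probability at most $C|I|/(\varepsilon|\theta|)$.
- The remaining values of $\xi_j$ have probability $2\varepsilon$. Conditionally on any such value, the definition of $\Lambda$ bounds the probability of $\mathcal E_\theta$ by $3\Lambda|I|/|\theta|$.

So in all cases $\mathbb P(\mathcal E_\theta)\le(C/\varepsilon+6\varepsilon\Lambda)|I|/|\theta|$. Summing by (10) and adding (9) gives
$$\Lambda\le C/\varepsilon+C\varepsilon\Lambda,$$
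with $C$ independent of $\varepsilon$ and $N$. Taking $\varepsilon$ small proves (4), and with it Theorem 4. $\square$

## 4. The estimate for the rows

Divide $H$ by $K$ and rename $K^2$ as $K$. We may then assume (H1) together with
$$\mathbb P(|W_{ij}|\le1)\ge\tfrac12\quad(i\ne j),\qquad\mathbb P(|W_{ii}|>t)\le1/t .$$
By (1), we may assume that $n$ is large in terms of $K$. Let $k=k(2K)$ be given by Theorem 4, and let $\ell=\lceil256\log n\rceil$.

Fix an index $i$, list it first, and write
$$H=\begin{pmatrix}h&w^T\\ w&B\end{pmatrix}.$$
The matrix $B$ is almost surely invertible. Let $f$ be the density of $h$, and put
$$Q=B^{-1},\qquad s=\langle Qw,w\rangle,\qquad U=(1+|Qw|^2)^{1/2},\qquad G=\{j\ne i:|W_{ij}|\le1\}.$$
If $h=s$, then $U^{-1}(1,-Qw)$ is a unit null vector of $H$. Define the events
$$\mathcal S=\{|(Qw)_G|\ge U/6\},\qquad\mathcal L=\{U^2<2\ell\}.$$
They say that this vector has substantial mass on $G$, or on the index $i$, respectively. We attach a subscript $i$ to these objects when needed.

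**Proposition 8.** *For every $A$,*
$$\sum_{i=1}^n\mathbb E\big[f_i(s_i)\mathbf 1_{\mathcal S_i\cup\mathcal L_i}\big]\le C\sqrt n .$$

*Proof.* **Step 1: a sum rule.** For an integer $1\le r<n-1$, define $\eta=\eta_{i,r}>0$ and $\pi_{i,r}$ by
$$\operatorname{tr}\frac{\eta^2}{B^2+\eta^2}=r,\qquad\pi_{i,r}=\Big(\frac{\eta^2}{H^2+\eta^2}\Big)_{ii}.$$
Note that $\eta$ depends only on $B$.

Interlacing gives $\mathcal N(H,I)\le\mathcal N(B_i,I)+1$ for every interval $I$. Let $\eta_*=\max_i\eta_{i,r}$. Apply the interlacing bound at the maximizing index, and integrate it over the superlevel sets of $x\mapsto\eta_*^2/(x^2+\eta_*^2)$. Since $\eta^2/(x^2+\eta^2)$ increases with $\eta$, we get
$$\sum_i\pi_{i,r}\le\operatorname{tr}\frac{\eta_*^2}{H^2+\eta_*^2}\le r+1 . \tag{13}$$

Put
$$\tau=1/\eta,\quad T=(B^2+\eta^2)^{-1/2},\quad S=BT^2,\quad a=1+|Tw|^2,\quad b=h-\langle Sw,w\rangle .$$
Then $\|T\|_{\rm HS}^2=r\tau^2$, and $|Sx|\le|Tx|$ for all $x$. Write $\mathrm i=\sqrt{-1}$. The Schur complement formula gives $((H-\mathrm i\eta)^{-1})_{ii}=(b-\mathrm i\eta a)^{-1}$. Taking imaginary parts,
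$$\pi_{i,r}=\frac a{a^2+\tau^2b^2}. \tag{14}$$

**Step 2: choosing $r$.** Call $r$ *good* if
$$\|Q_{GG}\|_{>k}\ge\tau\qquad\text{and}\qquad\sum_{j\in G}|Te_j|^2\ge\tau^2 . \tag{15}$$
Consider powers of two with $512k\le r<n-1$. We claim that each of them fails to be good with probability at most $3e^{-cr}$.

Condition on $B$, which is independent of $G$. The numbers $\eta^2|Te_j|^2$ lie in $[0,1]$ and sum to $r$. So Chernoff's bound handles the second condition in (15).

The eigenvalues of $\eta^2T^2$ also lie in $[0,1]$ and sum to $r$. Hence
$$\|Q\|_{>r/2}^2\ge\|T\|_{>r/2}^2\ge r\tau^2/2 .$$
Couple $G$ so that $G\supset G_1\cup G_2$, where $G_1,G_2$ are independent and each contains every index independently with probability $1/4$. This is possible because $7/16\le1/2$. Apply Lemma 6 first to the rows and then to the columns. With probability at least $1-2e^{-cr}$,
$$\|Q_{GG}\|_{>k}^2\ge\|Q_{G_1G_2}\|_{>k}^2\ge\tfrac1{16}\|Q_{G_1}\|_{>r/32}^2\ge\tfrac1{256}\|Q\|_{>r/2}^2\ge\tau^2 .$$
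This proves the claim.

Let $r_i$ be the smallest good power of two in the stated range, or $\infty$ if there is none. Then
$$\mathbb P(r_i=r)\le Ce^{-cr},\qquad\mathbb P(r_i=\infty)\le Ce^{-cn}. \tag{16}$$

**Step 3: conditioning.** Let $\mathbb E'$ denote expectation conditional on $B$, $G$ and $(w_j)_{j\notin G}$. These data determine $r_i$. In Steps 3–5 we assume $r=r_i<\infty$ and write $\bar\pi=\mathbb E'\pi_{i,r}$.

Conditionally, $w=m+\xi$, where $m=\mathbb E'w$ and $\xi$ is centred, vanishes outside $G$, and has $\xi_G\in\mathcal P_{2K}$. The variable $h$ is independent of $\xi$ and has density $f$.

As a function of $\xi_G$, the quantity $s$ is a quadratic polynomial with matrix $Q_{GG}$ and gradient $2(Qw)_G$. Theorem 4 therefore applies to it.

Put $\mu=\mathbb E'\langle Sw,w\rangle$ and define
$$Z=1+\tau+|Tm|,\qquad R(t)=Z+\frac{\tau|t-\mu|}Z,$$
$$X=\Big(1+\frac{|T\xi|^2}{\tau^2}+\frac{(\langle Sw,w\rangle-\mu)^2}{Z^2}\Big)^{1/2}.$$
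The number $Z$ and the function $R$ are determined by the conditioning, and $X^2$ is a polynomial in $\xi$ of degree at most $4$. We have
$$\langle Sw,w\rangle-\mu=2\langle Sm,\xi\rangle+\langle S\xi,\xi\rangle-\mathbb E'\langle S\xi,\xi\rangle,$$
with $|Sm|\le Z$ and $\|S\|_{\rm HS}\le\|T\|_{\rm HS}=\sqrt r\,\tau$. So (2) yields
$$\mathbb E'X^6\le Cr^3. \tag{17}$$
The definitions also give
$$\sqrt a\le ZX,\qquad Z\le2\sqrt a+2\tau X,\qquad|b-(h-\mu)|\le ZX . \tag{18}$$

We now prove two estimates on $R$:
$$R(s)\le3X(U+\tau)\quad\text{for every }w, \tag{19}$$
$$\int f(t)R(t)^{-2}\,dt\le Cr^3\bar\pi . \tag{20}$$

For (19), evaluate (14) at $h=s$. The null vector of $H$ shows that then $\pi_{i,r}\ge U^{-2}$, that is, $a^2+\tau^2b^2\le aU^2$. Hence $\sqrt a\le U$ and $\tau|b|\le U\sqrt a\le UZX$. By (18),
$$Z\le2U+2\tau X,\qquad\tau|s-\mu|/Z\le UX+\tau X .$$
Adding these proves (19).

For (20), fix $h$ and let $\mathbb E_\xi$ average over $\xi$ alone. Each $\xi_j$, $j\in G$, has variance at least $c$, since its density is bounded. By (15),
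$$\mathbb E_\xi a\ge1+|Tm|^2+c\tau^2\ge cZ^2 .$$
By (18), $a\le Z^2X^2\le ZR(h)X^2$ and $\tau|b|\le ZR(h)X$. Cauchy–Schwarz, (14) and (17) give
$$cZ^4\le(\mathbb E_\xi a)^2\le\mathbb E_\xi\pi_{i,r}\cdot\mathbb E_\xi\big[a(a^2+\tau^2b^2)\big]\le Cr^3Z^4R(h)^2\,\mathbb E_\xi\pi_{i,r}.$$
Dividing by $Z^4R(h)^2$ and integrating in $h$ proves (20).

**Step 4: the event $\mathcal S$.** Let $\rho$ run over the numbers $2^l$, $l\in\mathbb Z$. On $\mathcal S\cap\{\rho\le U+\tau<2\rho\}$, (15) and (19) give
$$|\nabla s|+\|Q_{GG}\|_{>k}\ge\rho/3,\qquad1\le X^2\min\{1,36\rho^2/R(s)^2\}.$$
Apply Theorem 4 with $P=X^2$ and $\varphi=f\min\{1,36\rho^2/R^2\}$, and sum over $\rho$. Using (17), then Cauchy–Schwarz and (20),
$$\mathbb E'[f(s)\mathbf 1_{\mathcal S}]\le Cr\int f(t)\sum_\rho\frac1\rho\min\Big\{1,\frac{36\rho^2}{R(t)^2}\Big\}dt\le Cr\int\frac{f(t)}{R(t)}\,dt\le Cr^{5/2}\bar\pi^{1/2}. \tag{21}$$

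**Step 5: the event $\mathcal L$.** Suppose first that $\tau>n^{1/4}$. On $\mathcal L$ we have $|Q_{GG}\xi_G+(Qm)_G|^2\le2\ell$. Since $f\le K$, Lemma 5 and (15) give
$$\mathbb E'[f(s)\mathbf 1_{\mathcal L}]\le C\ell^{3/2}\tau^{-3}\le Cn^{-1/2}. \tag{22}$$

Now suppose $\tau\le n^{1/4}$, and put $R_0=R(A_{ii})\ge1$. The function $R$ is Lipschitz with constant $\tau/Z\le\min(1,\tau)$. With probability at least $1/2$ we have $|h-A_{ii}|\le2$, and then $R(h)\le3R_0$. So (20) implies
$$R_0^{-2}\le Cr^3\bar\pi . \tag{23}$$

On $\mathcal L$, (19) gives $R_0\le3\sqrt{2\ell}\,(1+\tau)X+\tau|s-A_{ii}|$. Thus at least one of the following holds:
$$\text{(i)}\ \ |s-A_{ii}|\ge\frac{R_0}{2\tau},\qquad\qquad\text{(ii)}\ \ R_0\le6\sqrt{2\ell}\,(1+\tau)X .$$

For (i), use Theorem 4 with $\rho=\tau$ and $P=1$, followed by the tail assumption:
$$\mathbb E'[f(s)\mathbf 1_{\rm(i)}]\le\frac C\tau\,\mathbb P\Big(|W_{ii}|\ge\frac{R_0}{2\tau}\Big)\le\frac C{R_0}.$$

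For (ii), note that $\mathbb E'[f(s)X^2]\le Cr/(1+\tau)$. This follows from $f\le K$ when $\tau\le1$, and from Theorem 4 with $\rho=\tau$ otherwise. On (ii) we have $1\le C\ell(1+\tau)^{3/2}R_0^{-3/2}X^2$. Hence
$$\mathbb E'[f(s)\mathbf 1_{\rm(ii)}]\le Cr\ell(1+\tau)^{1/2}R_0^{-3/2}\le Cr\ell\,n^{1/8}R_0^{-3/2}.$$

Combining these bounds with (21)–(23), we have in all cases
$$\mathbb E'[f(s)\mathbf 1_{\mathcal S\cup\mathcal L}]\le Cr^4\big(\bar\pi^{1/2}+\ell n^{1/8}\bar\pi^{3/4}\big)+Cn^{-1/2}. \tag{24}$$

**Step 6: summation.** Let $\alpha\in\{1/2,3/4\}$. By Hölder's inequality, (16) and (13),
$$\begin{aligned}
\sum_i\mathbb E\big[r_i^4\,\bar\pi_i^{\alpha}\,\mathbf 1_{r_i<\infty}\big]
&\le\sum_rr^4\sum_i\mathbb P(r_i=r)^{1-\alpha}(\mathbb E\pi_{i,r})^\alpha\\
&\le C\sum_rr^4e^{-cr}\,n^{1-\alpha}(r+1)^\alpha\le Cn^{1-\alpha}.
\end{aligned}$$
On $\{r_i=\infty\}$ we use $f\le K$. By (24), the sum in the proposition is at most
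$$C\big(\sqrt n+\ell n^{3/8}+ne^{-cn}\big)\le C\sqrt n.\qquad\square$$

## 5. Proof of Theorem 1

**Every eigenvector is detected by the rows.** Put $\Gamma_{ij}=\mathbf 1\{j\in G_i\}$. Let $\mathcal D$ be the event that
$$\sum_{i\in J,\,j\in J'}\Gamma_{ij}\ge\ell^2/4\qquad\text{for all }\ell\text{-element sets }J,J' .$$
For fixed $J,J'$, this sum has mean at least $(\ell^2-\ell)/2\ge3\ell^2/8$. It is a linear combination of independent indicators whose squared coefficients sum to at most $2\ell^2$. Hoeffding's inequality and a union bound give
$$\mathbb P(\mathcal D^c)\le n^{2\ell}e^{-\ell^2/64}\le1/n .$$

We claim that on $\mathcal D$, every unit vector $u$ satisfies
$$1\le30\sum_iu_i^2\,\mathbf 1\big\{|u_{G_i}|\ge\tfrac16\ \text{ or }\ u_i^2>\tfrac1{2\ell}\big\}. \tag{25}$$
This is clear if the coordinates with $u_i^2>1/(2\ell)$ carry at least half of $\sum u_i^2$.

Otherwise, normalize the squares of the other coordinates to a probability vector $\nu$. Then $\nu_i\le\min(2u_i^2,1/\ell)$, so $\nu$ is a convex combination of uniform distributions on $\ell$-element sets. On $\mathcal D$ this gives $\sum_{i,j}\Gamma_{ij}\nu_i\nu_j\ge1/4$, and hence $\sum_iu_i^2|u_{G_i}|^2\ge1/16$. The indices with $|u_{G_i}|<1/6$ contribute at most $1/36$ to the last sum. Since $1/16-1/36>1/30$, (25) follows.

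**Spectral averaging.** Almost surely $H$ has simple spectrum and shares no eigenvalue with any $B_i$, because the exceptions lie in a proper algebraic set.

Fix $i$, $B$ and $w$. A number $\lambda\notin\operatorname{spec}B$ is an eigenvalue of $H$ exactly when
$$h=h_i(\lambda):=\lambda+\langle(B-\lambda)^{-1}w,w\rangle .$$
The corresponding unit eigenvector $u=u^{i,\lambda}$ is proportional to $(1,-(B-\lambda)^{-1}w)$, and $h_i'(\lambda)=u_i^{-2}$.

Let $g_i\ge0$ be an even function of $u$, which may also depend on the off-diagonal entries. Changing variables from $h$ to $\lambda$ gives
$$\mathbb E\sum_{(\lambda,u):\,\lambda\in I}u_i^2\,g_i(u)=\int_I\mathbb E\big[f_i(h_i(\lambda))\,g_i(u^{i,\lambda})\big]\,d\lambda, \tag{26}$$
where the sum is over the eigenpairs of $H$.

Take $g_i$ to be the indicator in (25). The integrand in (26) is then the $i$-th term of Proposition 8 for the shift $A-\lambda\,\mathrm{Id}$. Summing over $i$ and using (25),
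$$\mathbb E[\mathcal N(H,I)\mathbf 1_{\mathcal D}]\le C\sqrt n\,|I| .$$
Taking instead $g_i=\mathbf 1_{\mathcal D^c}$ gives
$$\mathbb E[\mathcal N(H,I)\mathbf 1_{\mathcal D^c}]\le Kn|I|\,\mathbb P(\mathcal D^c)\le K|I| .$$
This proves the first assertion. The second follows from it:
$$\mathbb P(\|H^{-1}\|_{\rm HS}\ge x)\le\mathbb E\sum_{\lambda\in\operatorname{spec}H}\min\{1,(x\lambda)^{-2}\}\le C\sqrt n\int_{\mathbb R}\min\{1,(x\lambda)^{-2}\}\,d\lambda=\frac{4C\sqrt n}x .$$

**The Hermitian case.** Let $G_i$ consist of those $j\ne i$ for which the real and imaginary parts of $W_{ij}$ both lie in $[-1,1]$. This has probability at least $1/2$. Conditionally on it, the two parts are independent and have densities at most $2K$.

Lemma 6 and the matrix identities above hold over $\mathbb C$, with adjoints in place of transposes and $|u_i|^2$ in place of $u_i^2$. When applying (2), Lemma 5 and Theorem 4, identify $\mathbb C^G$ with $\mathbb R^{2|G|}$. This repeats each singular value twice. Hilbert–Schmidt norms therefore grow by a factor $\sqrt2$, the quantities $\|\cdot\|_{>k}$ do not decrease, and still $|\nabla s|=2|(Qw)_G|$. The rest of the proof is unchanged. $\square$

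## 6. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** We use a large diagonal shift, as in the discrete examples of Rudelson and of Tao and Vu described in [6].

Let $A=-L\,\mathrm{Id}$. Suppose that $W_{ii}\in[L,L+\delta]$, that all other entries of $W$ lie in $[-D,D]$, and that
$$L>nD,\qquad\frac{nD^2}{L-nD}\le\delta . \tag{27}$$
In the notation of Section 4, $|h|\le\delta$ and $|s|\le\delta$. Since $H(1,-Qw)=(h-s,0)$, the matrix $H$ has an eigenvalue in $[-2\delta,2\delta]$.

(a) Take $\delta=1/n$, $L=2n^2$ and $D=1$, so that (27) holds. Let the off-diagonal entries be uniform on $[0,1]$, and the diagonal entries uniform on $[0,1-\delta]\cup[L,L+\delta]$. With probability $(1-1/n)^{n-1}\ge1/e$, exactly one diagonal entry lies in $[L,L+\delta]$. In that case $\|H^{-1}\|\ge n/2$.

(b) Choose $L_1\ge4$ and $L_{m+1}\ge4L_m$ with $\omega(L_m)\ge m+1$. Put $\delta_m=m/L_m$. Then $\delta_{m+1}\le\delta_m/2$ and $\sum_m\delta_m\le1/2$. Let $\zeta$ be uniform on the set
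$$\Big[0,\,1-\sum_m\delta_m\Big]\cup\bigcup_m[L_m,L_m+\delta_m],$$
which has length one.

Put $L_0=0$. For $L_{m-1}+1<t\le L_m+1$,
$$\mathbb P(\zeta>t)\le2\delta_m\le4m/t\le4\omega(t)/t .$$
For $t\le1$ the tail bound is trivial.

Fix $n$. Choose $D$ so that, with probability at least $1/2$, all entries of $W$ are at most $D$. Since $L_m\delta_m\to\infty$, (27) holds for $(L,\delta)=(L_m,\delta_m)$ when $m$ is large. The $n$ events described before (27), one for each $i$, are disjoint, and each has probability at least $\delta/2$. For $I=[-2\delta,2\delta]$ we obtain $\mathbb E\,\mathcal N(H,I)\ge n\delta/2=n|I|/8$. $\square$

**Proof of Corollary 3.** As in [9], we reduce to a single block. Let $n_-(M)$ be the number of negative eigenvalues of $M$. Then
$$\mathcal N\big(H,[\lambda-\varepsilon,\lambda)\big)=n_-(H-\lambda)-n_-(H-\lambda+\varepsilon).$$
Add $\varepsilon$ to one diagonal block at a time. The right side becomes a sum over $\alpha$ of terms $n_-(M)-n_-(M+\varepsilon\Pi_\alpha)$. Here $\Pi_\alpha$ is the coordinate projection onto block $\alpha$, and $M$ has the same form as $H$.

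The principal submatrix of $M$ complementary to block $\alpha$ is almost surely invertible. Its Schur complement has the form $A'+W_\alpha$, with $A'$ independent of $W_\alpha$. By additivity of inertia,
$$n_-(M)-n_-(M+\varepsilon\Pi_\alpha)=\mathcal N\big(A'+W_\alpha,[-\varepsilon,0)\big).$$
By Theorem 1 this has mean at most $C\sqrt{n_\alpha}\,\varepsilon$. Summing over $\alpha$ proves the first claim.

For the band matrix, split the indices into $\lceil n/b\rceil$ consecutive blocks of size at most $b$, and condition on the entries outside the diagonal blocks. The first claim, applied to $\sqrt b\,H$ and the interval $\sqrt b\,I$, gives $\mathbb E\,\mathcal N(H,I)\le C\lceil n/b\rceil\,b\,|I|\le2Cn|I|$. $\square$
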